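\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\EE}{\mathbb E}
\newcommand{\bG}{\overline G}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
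\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Stab}{Stab}

\title{Strong solidity in relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the von Neumann algebra of a finitely generated relatively hyperbolic group is strongly solid if and only if those of its peripheral subgroups are. This follows from a trichotomy for normalisers of amenable subalgebras, which holds for arbitrary peripheral subgroups and for all probability measure preserving actions. Neither weak amenability nor exactness is needed. In particular, there are continuum many strongly solid factors with property (T).
\end{abstract}

\maketitle

\section{Introduction}

A tracial von Neumann algebra is \emph{strongly solid} if the normaliser of each diffuse amenable subalgebra generates an amenable algebra. The notion is due to Ozawa and Popa, who showed that the free group factors have this property \cite{OP}. It is the counterpart of an elementary fact about hyperbolic groups: an infinite amenable subgroup has amenable normaliser. In a relatively hyperbolic group the same fact holds outside of the peripheral subgroups, which leads to the following problem.

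\begin{question*}
Let $G$ be a relatively hyperbolic group. Is $L(G)$ strongly solid whenever the algebras of the peripheral subgroups are? More generally, which amenable subalgebras of a crossed product by $G$ have non-amenable normaliser?
\end{question*}

For hyperbolic groups the answer is known. Chifan and Sinclair proved strong solidity \cite{CS}, and Popa and Vaes then treated arbitrary actions \cite{PV1,PV2}. Below, $A\prec Q$ means that a corner of $A$ embeds into $Q$ in the sense of Popa (see Section~\ref{sec:prelims}).

\begin{theorem*}[Popa--Vaes]
Let a hyperbolic group $G$ act on a tracial von Neumann algebra $B$, preserving the trace. If $A\subset B\rtimes G$ is amenable, then either $A\prec B$ or the normaliser of $A$ generates an algebra that is amenable relative to $B$.
\end{theorem*}

These proofs have two inputs, biexactness and weak amenability. The first is not enough on its own: the group $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$ is biexact \cite{Oz09} and has an infinite normal abelian subgroup. The second is unavailable for general relatively hyperbolic groups, since it passes to subgroups and any finitely generated group can be peripheral.

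There has been progress in several directions. Ioana \cite{Ioana} and Vaes \cite{Vaes} described normalisers in amalgamated free products, which settles the question for free products of groups. Chifan, Ioana and Kida dealt with Cartan subalgebras when the peripheral subgroups are residually finite \cite{CIK}. More recently, Chifan, Toyosawa and Yang studied biexactness relative to the peripheral subgroups, with applications to relative commutants and to Cartan subalgebras for certain of these groups \cite{CTY}. Osin, Toyosawa and Yang obtained proper proximality \cite{OTY}, which controls weakly compact Cartan subalgebras. Amenable absorption for certain subalgebras coming from subgroups is proved in \cite{ACFI}. None of these results describes the normaliser of a general amenable subalgebra, and to our knowledge the question has been open even for amenable peripheral subgroups.

The purpose of this article is to answer it, with no assumption on the peripheral subgroups.

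\begin{alphtheorem}\label{thmA}
Let $G$ be a finitely generated group that is hyperbolic relative to subgroups $H_1,\dots,H_n$. Let $G$ act on an amenable tracial von Neumann algebra $B$, preserving the trace, and write $M=B\rtimes G$. Let $p\in M$ be a projection, $A\subset pMp$ an amenable subalgebra, and $N$ the algebra generated by the normaliser of $A$ in $pMp$. Then at least one of the following holds:
\begin{enumerate}
\item $A\prec B$;
\item $N\prec B\rtimes H_i$ for some $i$;
\item $N$ is amenable.
\end{enumerate}
\end{alphtheorem}

The case $B=L^\infty(\Omega)$ covers all probability measure preserving actions. The case $B=\mathbb C$ gives the following.

\begin{alphcorollary}\label{corB}
With $G$ as above, $L(G)$ is strongly solid if and only if every $L(H_i)$ is. In particular, $L(G)$ is strongly solid if the peripheral subgroups are amenable.
\end{alphcorollary}

Hyperbolic groups supply only countably many strongly solid factors with property (T). Varying the peripheral subgroup supplies many more.

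\begin{alphcorollary}\label{corC}
There are continuum many pairwise non-isomorphic strongly solid $\mathrm{II}_1$ factors with property (T).
\end{alphcorollary}

\medskip

Let us sketch the proof of Theorem~\ref{thmA}. The geometric idea comes from the work of MacManus and Mineh on tilings \cite{MM}, which builds on that of Akhmedov \cite{Akh}. They use \emph{swingers}: long elements $z$ that every short non-trivial element turns in a new direction. The elements of $G$ that cancel against a swinger form a well-separated set, and this allows tiles to be laid down in order of length without overlapping.

We use this separation to build a set $Y\subset G$, near a given boundary point, whose relevant translates are pairwise nested or disjoint. The tiling step is then replaced by orthogonalisation: a vector supported in $Y$ can be perturbed so that its translates become orthogonal. This gives enough control over Fourier truncations to prove that sequences of \emph{unitaries} of $M$ act with north--south dynamics on functionals at infinity (Proposition~\ref{prop:NS}). The rest resembles the argument for subgroups. The algebra $A$ fixes a functional at infinity, and so fixes all its translates under the normaliser. If these translates run off to infinity, they must converge to the attracting functional of a sequence in $A$, which is therefore fixed by the normaliser.

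Several ingredients have a history. The use of invariant states on a boundary crossed product follows Boutonnet and Carderi \cite{BC}; see also \cite{BIP}. The orthogonalisation is the innovation construction of prediction theory \cite{HL}. Related ideas appear in the work of Kuhn and Steger on boundary representations of free groups \cite{KS}. For free groups, $L^p$ bounds for truncations of this kind were proved by Mei and Ricard by a different method \cite{MR}. Passing from coarse to exact nesting is in the spirit of \cite{BBFS}.


\section{Preliminaries}\label{sec:prelims}

\subsection{Hyperbolic spaces}
Let $G$ act properly by isometries on a proper geodesic hyperbolic space $X$ with basepoint $o$. For $g,h\in G$ we write
\[
\abs g=d(o,go),\qquad (g,h)=\tfrac12\big(\abs g+\abs h-\abs{g^{-1}h}\big).
\]
Each set $\{g:\abs g\le r\}$ is finite, and there is $\delta>0$ such that
\begin{equation}\label{eq:hyp}
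(g,h)\ge\min\{(g,k),(k,h)\}-\delta\qquad(g,h,k\in G).
\end{equation}
Expanding the definitions gives
\begin{equation}\label{eq:id}
(g,gk)=\abs g-(g^{-1},k),\qquad (gk,gk')=\abs g+(k,k')-(g^{-1},k)-(g^{-1},k').
\end{equation}

Let $\partial G\subset\partial X$ be the limit set. The space $\bG=G\sqcup\partial G$ is compact and metrisable, it contains $G$ as a dense open discrete subset, and $G$ acts on it by left translation. We fix a metric on $\bG$ and use three standard facts.
\begin{itemize}
\item[(B1)] If $(g_j,h_j)\to\infty$, then the distance between $g_j$ and $h_j$ in $\bG$ tends to $0$.
\item[(B2)] If $C,C'\subset\bG$ are closed and disjoint, then $(g,h)$ is bounded for $g\in C\cap G$ and $h\in C'\cap G$.
\item[(B3)] If $g_j$ and $h_j$ converge to the same point of $\partial G$, then $(g_j,h_j)\to\infty$.
\end{itemize}
By (B1), $f(gs)-f(g)\to0$ as $\abs g\to\infty$, for every $f\in C(\bG)$ and $s\in G$.

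\subsection{Relatively hyperbolic groups}
A finitely generated group $G$ is \emph{hyperbolic relative to} $H_1,\dots,H_n$ if it has an action as above that is geometrically finite on $\partial X$, and the $H_i$ represent the conjugacy classes of maximal parabolic subgroups \cite{Bowditch,Hruska}. Thus each $H_i$ is infinite (finite peripheral subgroups can always be discarded), and $n=0$ is allowed. We fix such a group and action for the rest of the paper. Then $\partial G$ is the Bowditch boundary.

A subgroup $K\le G$ is \emph{almost malnormal} if $K\cap gKg^{-1}$ is finite for all $g\notin K$. The following is standard \cite{Bowditch,Osin}.

\begin{lemma}\label{lem:stabilisers}
Each $H_i$ is almost malnormal. Only countably many points of $\partial G$ have infinite stabiliser. Each such stabiliser is either conjugate to some $H_i$, or contained in an almost malnormal virtually cyclic subgroup.
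\end{lemma}

We write $Z_0$ for the set of points of $\partial G$ with finite stabiliser, so that $\bG-Z_0$ is countable.

\begin{theorem}[Karpinski \cite{Kar}]\label{thm:hyperfinite}
The orbit equivalence relation of $G$ on $\partial G$ is an increasing union of Borel equivalence relations with finite classes.
\end{theorem}

\subsection{Crossed products}
All tracial von Neumann algebras are assumed to have separable predual. We refer to \cite{BO} for generalities, and use freely that amenability, injectivity and hyperfiniteness agree \cite{Connes}. We fix a free ultrafilter $\omega$ on $\mathbb N$.

Let $M=B\rtimes G$ be as in Theorem~\ref{thmA}, with trace $\tau$ and canonical unitaries $u_g$. Let $M_0$ be the linear span of the sets $Bu_g$. The algebra $\ell^\infty(G)$ acts on $L^2(M)$ by $f\cdot bu_g=f(g)bu_g$, and this action commutes with $B$. For $U\subset G$ we write $P_U$ for the projection given by the indicator function of $U$. Then $u_gP_Uu_g^*=P_{gU}$. A vector $y$ is \emph{supported in $U$} if $P_Uy=y$. A bounded sequence $(y_j)$ in $L^2(M)$ is \emph{null} if $\norm{P_Uy_j}_2\to0$ for every finite $U$. If $(y_j)$ is null and bounded in operator norm, then so is $(xy_jx')$ for all $x,x'\in M$.

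\begin{theorem}[Popa {\cite[\S2]{Popa}}]\label{thm:popa}
Let $A\subset qMq$ and $Q\subset M$ be von Neumann subalgebras. The following are equivalent.
\begin{enumerate}
\item There is no sequence $v_j\in\cU(A)$ with $\norm{\EE_Q(xv_jy)}_2\to0$ for all $x,y\in M$.
\item There are a projection $e\in M_k(Q)$, a normal unital $*$-homomorphism $\theta\colon A\to eM_k(Q)e$, and a nonzero partial isometry $w\in qM_{1,k}(M)e$ with $aw=w\theta(a)$ for all $a\in A$.
\end{enumerate}
\end{theorem}

We write $A\prec Q$ when these conditions hold. For a subgroup $K\le G$, we have $A\not\prec B\rtimes K$ exactly when there are $v_j\in\cU(A)$ with $\norm{P_{gKh}v_j}_2\to0$ for all $g,h\in G$.

By a \emph{normalising group} for $A\subset qMq$ we mean a group $\cG$ with $\cU(A)\subset\cG\subset\cU(qMq)$ whose elements normalise $A$. We write $\cG''$ for the von Neumann subalgebra of $qMq$ it generates. The next lemma is Popa's well-known mixing argument \cite{Popa,IPP}. We include a proof in the form that we need.

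\begin{lemma}\label{lem:malnormal}
Let $K\le G$ be almost malnormal, and let $\cG$ be a normalising group for $A\subset qMq$. If $A\prec B\rtimes K$ and $A\not\prec B$, then $\cG''\prec B\rtimes K$.
\end{lemma}

\begin{proof}
Put $Q=B\rtimes K$ and $N=\cG''$. Take $e,\theta,w$ as in Theorem~\ref{thm:popa}, and let $\EE$ be the entrywise expectation onto $Q$. As $\EE(w^*w)$ commutes with $\theta(A)$, we may assume that its support is $e$. Let $v_j\in\cU(A)$ be null. Then $\theta(v_j)\EE(w^*w)=\EE(w^*v_jw)$ is entrywise null, and hence so is $\theta(v_j)$.

Given $u\in\cG$, the element $y=w^*uw-\EE(w^*uw)$ satisfies $\theta(uv_ju^*)y=y\theta(v_j)$. Hence $\norm{\EE(yy^*)}_2=\norm{\EE(y\theta(v_j)y^*)}_2$. The right hand side tends to $0$, because $K\cap g^{-1}Kh$ is finite for $g,h\notin K$. Thus $y=0$, and $w^*Nw\subset M_k(Q)$.

If $N\not\prec Q$, we therefore find $u_j\in\cU(N)$ with $\norm{w^*xu_jx'w}_2\to0$ for all $x,x'\in N$. It follows that $\norm{su_js}_2\to0$, where $s$ is the supremum of the projections $xww^*x^*$ for $x\in\cU(N)$. This is absurd, as $s$ is nonzero and commutes with $N$.
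\end{proof}


\section{Swingers and laminar sets}\label{sec:swingers}

This section is purely geometric. We first observe that all elements near a point of $Z_0$ are swingers, up to a finite subgroup.

\begin{lemma}\label{lem:swinger}
Let $\xi\in Z_0$ have stabiliser $F$, and let $r>0$. There is $L_0>0$ with the following property. For every $L$, every sufficiently small neighbourhood $O$ of $\xi$ and all $z,z'\in O\cap G$, we have
\[
(z,bz')<L_0\quad\text{if $b\notin F$ and $\abs b\le r$},\qquad (z,bz')\ge L\quad\text{if $b\in F$}.
\]
\end{lemma}

\begin{proof}
There are finitely many $b\notin F$ with $\abs b\le r$, and each moves $\xi$. So some closed neighbourhood of $\xi$ is disjoint from its translates by these elements, and (B2) gives $L_0$. The second inequality follows from (B3).
\end{proof}

The first inequality implies $\abs{z^{-1}bz}\ge2\abs z-r-2L_0$, which for long $z$ is an estimate of the kind that defines swingers in \cite{MM}. The next lemma will convert it into separation.

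\begin{lemma}\label{lem:aligned}
Let $x=gk$ and $x'=g'k'$, where $\abs g\le\abs{g'}$, $(g^{-1},k)\le t$ and $(g'^{-1},k')\le t$. Write $h=g^{-1}g'$.
\begin{enumerate}
\item If $(x,x')\ge\abs g-t$, then $\abs h\le\abs{g'}-\abs g+2t+4\delta$.
\item If $x=x'$, then $(h^{-1},k')\le2t+2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:id}, both $(g,x)$ and $(g',x')$ are at least $\abs g-t$. Under the hypothesis of (1), two applications of \eqref{eq:hyp} give $(g,g')\ge\abs g-t-2\delta$, which is the conclusion.

If $x=x'$, then $(x,x')=\abs x\ge(g,x)\ge\abs g-t$, so (1) applies. Also $\abs{k'}\le\abs x-\abs{g'}+2t$ and $\abs k\ge\abs x-\abs g$. Since $hk'=k$, we get $2(h^{-1},k')=\abs h+\abs{k'}-\abs k\le4t+4\delta$.
\end{proof}

\begin{definition}
Let $Y\subset G$ be nonempty. A set $D\subset G$ is \emph{$Y$-laminar} if, for all distinct $g,g'\in D$, either $gY$ and $g'Y$ are disjoint or one is a proper subset of the other.
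\end{definition}

\begin{proposition}\label{prop:laminar}
Let $C\subset\bG$ be closed, let $D=(C\cap G)^{-1}$, and let $\xi\in Z_0-C$. Then $\xi$ has an open neighbourhood $O$, with closure disjoint from $C$, such that the following holds. If $O'\subset O$ is open and $Y_0\subset G$ is a nonempty set with closure in $O'$, then there is a set $Y$ with $Y_0\subset Y\subset O'\cap G$ such that $D$ is a finite union of $Y$-laminar sets.
\end{proposition}

\begin{proof}
Fix a closed neighbourhood $O_0$ of $\xi$ disjoint from $C$. By (B2) there is $t_0\ge0$ with $(g^{-1},k)\le t_0$ for all $g\in D$ and $k\in O_0\cap G$. Set
\[
t=2t_0+3\delta,\qquad c=2t+3\delta,\qquad r=c+2t+4\delta.
\]
Let $F$ and $L_0$ be as in Lemma~\ref{lem:swinger} for this $r$. Let $O\subset O_0$ be an open neighbourhood given by that lemma for $L=L_0+2c$. Write $S=O\cap G$ and
\[
E=\{h\in G:(h^{-1},k)\le t\text{ for all }k\in S\}.
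\]
If $h\in E$, $b\in F$ and $k,k'\in S$, then $(k,bk')\ge L>t+\delta$, so \eqref{eq:hyp} gives $(h^{-1},bk')\le t+\delta$. By \eqref{eq:id},
\begin{equation}\label{eq:small}
(hk,hbk')\ge\abs h+L-2t-\delta.
\end{equation}
A \emph{chain} is a finite sequence of sets $h_1S,\dots,h_lS$, with $h_i\in E$, in which consecutive sets intersect.

\begin{claim}\label{claim:chain}
If $x,x'$ lie in the union of a chain and $m=\min_i\abs{h_i}$, then $(x,x')\ge m+L-c$.
\end{claim}

\begin{proof}
We use induction on the length of the chain. Call $h_iS$ \emph{large} if $\abs{h_i}<m+c$. Each maximal run of sets that are not large is a shorter chain. By induction, any two points in the union of such a run have Gromov product at least $m+L$.

Let $hS$ and $h'S$ be large sets with no large set between them, labelled so that $\abs h\le\abs{h'}$. There are $y=hk$ and $y'=h'k'$, with $k,k'\in S$, such that $(y,y')\ge m+L-c$. Indeed, if the two sets are adjacent we take $y=y'$ and use \eqref{eq:small}, and otherwise we use the run between them. Thus $(y,y')>\abs h+L_0$. By Lemma~\ref{lem:aligned}(1), the element $b=h^{-1}h'$ has $\abs b\le r$. By \eqref{eq:id} we have $(k,bk')\ge(y,y')-\abs h>L_0$. Lemma~\ref{lem:swinger} now forces $b\in F$.

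So all the large sets come from a single coset of $F$. By \eqref{eq:small}, any two points in their union have product at least $m+L-2t-\delta$. Every other point of the chain lies in a run that meets a large set. Two applications of \eqref{eq:hyp} finish the proof.
\end{proof}

Now let $O'$ and $Y_0$ be given. By (B1) there is $r_1\ge2t+1$ such that $x\in O'$ whenever $x\in G$ and $(x,y)\ge r_1$ for some $y\in Y_0$. Let $E_1=\{h\in E:\abs h\ge r_1\}$, and define
\[
Y_{i+1}=Y_i\cup\bigcup\{hY_i:h\in E_1,\ hY_i\cap Y_i\ne\emptyset\},\qquad Y=\bigcup_iY_i.
\]
We check by induction that $Y_i\subset O'$, and that each point of $Y_i-Y_0$ lies in a chain that meets $Y_0$ and uses only elements of $E_1$. If this holds for $i$, then $hY_i\subset hS$ for all $h$, which gives the second assertion for $i+1$. The first then follows from Claim~\ref{claim:chain} and the choice of $r_1$.

Thus $Y_0\subset Y\subset O'\cap G$. By construction, if $h\in E_1$ and $hY$ meets $Y$, then $hY\subset Y$. This inclusion is proper, since $\abs{hk}\ge\abs h+\abs k-2t\ge\abs k+1$ for all $k\in Y$.

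Finally, the graph that joins $g$ to $g'$ when $\abs{g^{-1}g'}<r_1$ has bounded degree. So $D$ is a finite union of sets whose distinct elements satisfy $\abs{g^{-1}g'}\ge r_1$. Let $g,g'$ be distinct elements of one such set, with $\abs g\le\abs{g'}$ and $gY\cap g'Y\ne\emptyset$, and put $h=g^{-1}g'$. Lemma~\ref{lem:aligned}(2) gives $k'\in S$ with $(h^{-1},k')\le2t_0+2\delta$. As $(k,k')\ge L>t$ for all $k\in S$, it follows from \eqref{eq:hyp} that $h\in E$. Hence $h\in E_1$, and $g'Y$ is a proper subset of $gY$.
\end{proof}


\section{Functionals at infinity}\label{sec:functionals}

We regard $C(\bG)$ as a subalgebra of $\ell^\infty(G)$, and consider the following C$^*$-algebras of operators on $L^2(M)$:
\[
\cA=C^*(M_0,C(\bG))\ \subset\ \cB=C^*(M_0,\ell^\infty(G)).
\]
The elements $bu_sf$, with $b\in B$, $s\in G$ and $f\in C(\bG)$, span a dense subspace of $\cA$. A positive functional $\varphi$ on $\cA$ restricts to a measure $\mu_\varphi$ on $\bG$.

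A vector $\zeta$ in a representation $\cH$ of $\cA$ or $\cB$ is \emph{bounded} if $\norm{x\zeta}\le\norm x_2$ for all $x\in M_0$. The map $x\mapsto x\zeta$ then extends to a contraction $V\colon L^2(M)\to\cH$ that commutes with the left action of $M_0$. If $x\in M$ and $\norm x\le1$, then $Vx$ is again a bounded vector.

A positive functional $\varphi$ on $\cA$ is \emph{subtracial} if its GNS vector is bounded. In that case we define, for $x\in M$,
\[
(x\cdot\varphi)(T)=\ip{TVx}{Vx}\qquad(T\in\cA).
\]
If $x_k\in M_0$ tend to $x$ in $L^2(M)$, then $\varphi(x_k^*\,\cdot\,x_k)$ tends to $x\cdot\varphi$ in norm, uniformly in $\varphi$. So $\varphi\mapsto x\cdot\varphi$ is weak$^*$ continuous on subtracial functionals. For a group $\cG\subset\cU(qMq)$, we call $\varphi$ \emph{$\cG$-invariant} if $u\cdot\varphi=\varphi$ for all $u\in\cG$.

There is another description of this action. Let $M_r$ be the norm closure of $M_0$. Then $M$ is a direct summand of $M_r^{**}\subset\cA^{**}$, which gives a normal, not necessarily unital, embedding $\iota\colon M\to\cA^{**}$. A subtracial $\varphi$ is dominated by $\tau$ on $M_r$, so its GNS vector satisfies $\iota(x)\zeta=Vx$. Hence $x\cdot\varphi=\varphi(\iota(x)^*\,\cdot\,\iota(x))$, and $(xy)\cdot\varphi=x\cdot(y\cdot\varphi)$ for contractions $x,y$.

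For a nonzero projection $q\in M$, let $\cS_q$ be the set of positive functionals on $\cA$ with $\varphi(x)=\tau(xq)$ for all $x\in M_0$. This is a weak$^*$ compact set of subtracial functionals, and it is preserved by $\cU(qMq)$. For $\varphi\in\cS_q$ we have $\ip{Vy}{Vy'}=\ip{yq}{y'q}$.

\begin{lemma}\label{lem:exists}
If $A\subset qMq$ is amenable, then $\cS_q$ contains a $\cU(A)$-invariant functional.
\end{lemma}

\begin{proof}
Let $A_k$ be an increasing sequence of finite-dimensional unital subalgebras generating $A$. Put $\varphi(T)=\lim_{k\to\omega}\int_{\cU(A_k)}\ip{Ta}{a}\,da$, using Haar measure. Then $\varphi\in\cS_q$, and $\varphi$ is invariant under each $\cU(A_k)$. The union of these groups is $\norm{\cdot}_2$-dense in $\cU(A)$.
\end{proof}

\begin{lemma}\label{lem:atoms}
Let $A\subset qMq$, and suppose that $A\not\prec B\rtimes\Stab(\xi)$ for every $\xi\in\bG$. If $\varphi$ is subtracial and $\cU(A)$-invariant, then $\mu_\varphi$ is carried by $Z_0$.
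\end{lemma}

\begin{proof}
As $\bG-Z_0$ is countable, it is enough to show that $\mu_\varphi$ has no atoms. Fix $\xi\in\bG$, with stabiliser $K$. Let $\zeta$ be the GNS vector, and let $e(\cdot)$ be the spectral measure of $C(\bG)$. For $x\in M_0$ and $h\in G$ we have
\[
e(\xi)\,x\,e(h\xi)=e(\xi)\,x',\qquad\text{where }x'=P_{Kh^{-1}}x\in M_0.
\]
Given $\eps>0$, choose distinct points $h_1\xi,\dots,h_l\xi$ carrying all but $\eps^2$ of the mass of $G\xi$. Since $e(G\xi)$ commutes with $M_0$, every contraction $x\in M_0$ satisfies
\[
\norm{e(\xi)Vx}\le\eps+\sum_{i=1}^l\norm{P_{Kh_i^{-1}}x}_2.
\]
By Kaplansky's density theorem this holds for all contractions $x\in M$. For $x\in\cU(A)$ the left hand side equals $\mu_\varphi(\{\xi\})^{1/2}$, and by hypothesis we can make the sum arbitrarily small.
\end{proof}

The next lemma is where we use that $B$ is amenable.

\begin{lemma}\label{lem:amenable}
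Let $\cG\subset\cU(qMq)$ be a group. Suppose that $\varphi$ is a nonzero $\cG$-invariant subtracial functional, with $\mu_\varphi$ carried by $Z_0$. Then $\cG''$ has a nonzero amenable direct summand.
\end{lemma}

\begin{proof}
We work in the GNS representation of $\varphi$, and first show that $W=\cA''$ is injective. Here $B$ acts normally, and the spectral measure of $C(\bG)$ is carried by $Z_0$. The algebra generated by $B$ and $C(\bG)$ is hyperfinite, so its commutant $W_1$ is injective. Bounded Borel functions on $Z_0$ define central elements of $W_1$, and $W'$ is the fixed algebra for the conjugation action of $G$ on $W_1$.

Let $\sim_k$ be the increasing finite equivalence relations of Theorem~\ref{thm:hyperfinite}. For $\xi\in Z_0$ the set $\{g:g^{-1}\xi\sim_k\xi\}$ is finite. Let $g\mapsto m_{k,g}(\xi)$ be the uniform probability measure on it. Define unital completely positive maps on $W_1$ by
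\[
\Psi_k(T)=\sum_{g\in G}m_{k,g}\,u_gTu_g^*.
\]
They restrict to the identity on $W'$. For $s\in G$, the operators $u_s\Psi_k(T)u_s^*$ and $\Psi_k(T)$ agree over the set $\{\xi:s^{-1}\xi\sim_k\xi\}$, and these sets increase to $Z_0$. So $\lim_{k\to\omega}\Psi_k$ is a conditional expectation of $W_1$ onto $W'$. Hence $W'$ is injective, and so is $W$.

Let $e\in W$ be the support of $\varphi$. The centraliser of $\varphi$ in $eWe$ is a finite injective algebra. By invariance, $e\le\iota(q)$, and for $u\in\cG$ the operator $\iota(u)$ commutes with $e$ and $\iota(u)e$ lies in this centraliser. Thus $x\mapsto\iota(x)e$ is a nonzero normal $*$-homomorphism from $\cG''$ to a finite injective algebra, and the lemma follows.
\end{proof}


\section{North--south dynamics for unitaries}\label{sec:dynamics}

If $c$ is a bounded vector, there is no reason for $P_Yc$ to be bounded. The following lemma provides a substitute.

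\begin{lemma}\label{lem:innovation}
Let $c$ be a bounded vector in a representation $\cH$ of $\cB$, let $Y\subset G$ be nonempty, and let $0<\eta\le1$. There is $c'\in P_Y\cH$ with $\norm{c'-P_Yc}\le\eta$ such that
\[
\norm{xc'}\le2\eta^{-1}\norm x_2
\]
for every $x\in M_0$ that is supported in a $Y$-laminar set.
\end{lemma}

\begin{proof}
The set $\Sigma=\{h\in G:hY\subsetneq Y\}$ is closed under multiplication and does not contain $1$. Let $M_\Sigma$ be the span of the sets $Bu_h$ with $h\in\Sigma$. In the $M_0$-module $\cH\oplus L^2(M)$, consider the vector $\nu=(P_Yc,\eta^{-1}1)$. Let $\Pi$ be the projection onto the closure of $M_\Sigma\nu$. We put $\nu'=\nu-\Pi\nu$, and let $c'$ be its first coordinate.

For $y\in M_\Sigma$ we have $yP_Y=P_YyP_Y$ and $\tau(y)=0$. Hence $c'\in P_Y\cH$, and
\[
\abs{\ip{y\nu}{\nu}}=\abs{\ip{P_Yc}{y^*c}}\le\norm y_2\le\eta\norm{y\nu}.
\]
This shows that $\norm{\Pi\nu}\le\eta$, so $\norm{c'-P_Yc}\le\eta$. The range of $\Pi$ is $B$-invariant, so $\Pi$ commutes with $B$. Therefore
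\begin{equation}\label{eq:Bbound}
\norm{b\nu'}^2\le\norm{b\nu}^2\le(1+\eta^{-2})\norm b_2^2\qquad(b\in B).
\end{equation}

Let $g,g'$ be distinct elements of a $Y$-laminar set. We claim that $u_gB\nu'$ is orthogonal to $u_{g'}B\nu'$. If $g^{-1}g'\in\Sigma$, this holds because $M_\Sigma\nu'$ lies in the range of $\Pi$. The case $g'^{-1}g\in\Sigma$ is symmetric. Otherwise $gY$ and $g'Y$ are disjoint, and then so are $g(\Sigma\cup\{1\})$ and $g'(\Sigma\cup\{1\})$. The two coordinates of $\nu'$ are supported in $Y$ and $\Sigma\cup\{1\}$ respectively, which proves the claim. Writing $x=\sum u_gb_g$, the result follows from the claim and \eqref{eq:Bbound}.
\end{proof}

A null sequence $v_j\in\cU(qMq)$ has \emph{attracting} and \emph{repelling} functionals $\Phi^+,\Phi^-\in\cS_q$, given by
\[
\Phi^+(T)=\lim_{j\to\omega}\ip{Tv_j}{v_j},\qquad\Phi^-(T)=\lim_{j\to\omega}\ip{Tv_j^*}{v_j^*}.
\]
Two elements of $\cS_q$ are at distance at most $2\tau(q)$, with equality when they are orthogonal. We show that an invariant functional that is nearly orthogonal to $\Phi^-$ must be close to $\Phi^+$.

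\begin{proposition}\label{prop:NS}
Let $(v_j)$ and $\Phi^\pm$ be as above. Let $(\varphi_\alpha)$ be a net in $\cS_q$ with $v_j\cdot\varphi_\alpha=\varphi_\alpha$ for all $j$ and $\alpha$. Suppose that $\norm{\varphi_\alpha-\Phi^-}\to2\tau(q)$, and that $\varphi_\alpha$ converges weak$^*$ to a functional $\psi$ with $\mu_\psi$ carried by $Z_0$. Then $\psi=\Phi^+$.
\end{proposition}

\begin{proof}
The hypothesis on norms gives $T_\alpha\in\cA$ with $0\le T_\alpha\le1$ and
\begin{equation}\label{eq:orth}
\varphi_\alpha(1-T_\alpha)+\Phi^-(T_\alpha)\to0.
\end{equation}
Extend $\varphi_\alpha$ to a positive functional on $\cB$. Let $\zeta$ be the GNS vector of the extension and $V$ the associated contraction. We suppress their dependence on $\alpha$.

Fix $x=bu_s$ with $\norm b\le1$, and a real function $f\in C(\bG)$ with $\norm f\le1$. It suffices to show that $\psi(xf)=\Phi^+(xf)$. The vector $c=c_{\alpha,j}=V(x^*v_j)$ is bounded. By invariance, $\varphi_\alpha(xf)=\ip{Vv_j}{fc}$. Also $\ip{xfv_j}{v_j}=\ip{V(fv_j)}{c}$. We must therefore prove that
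\[
\Delta_{\alpha,j}=\ip{Vv_j}{fc}-\ip{V(fv_j)}{c}
\]
satisfies $\lim_\alpha\lim_{j\to\omega}\abs{\Delta_{\alpha,j}}=0$.

Let $0<\eps<1$. Choose $t_1,\dots,t_m\in[-1,1]$, with $m\le3/\eps$, so that every point of $[-1,1]$ is at distance less than $\eps$ from some $t_i$. Put
\[
C_i=\{\abs{f-t_i}\ge\eps\}\subset\bG,\qquad\chi_i=\operatorname{sign}(t_i-f)\max\{\abs{t_i-f}-2\eps,0\}.
\]
Then $\chi_i\in C(\bG)$, $\norm{\chi_i}\le2$ and $\norm{t_i-f-\chi_i}\le2\eps$.

Let $\mu$ be the measure $f_0\mapsto\psi(u_sf_0u_s^*)$. It is a translate of $\mu_\psi$, so it is carried by $Z_0$. Each point of $Z_0$ lies outside some $C_i$, and so has a neighbourhood as in Proposition~\ref{prop:laminar} for $C=C_i$. Countably many of these neighbourhoods cover $Z_0$. By inner regularity there are finitely many disjoint nonempty compact sets $K_l$, each inside one such neighbourhood, that carry all but $\eps^2$ of the mass of $\mu$. Thicken them to disjoint open sets and apply Proposition~\ref{prop:laminar}. We obtain disjoint sets $Y_l\subset G$, open sets $O_l\supset K_l$ with $O_l\cap G\subset Y_l$, and indices $i(l)$ such that:
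\begin{itemize}
\item the closure of $Y_l$ is disjoint from $C_{i(l)}$;
\item $(C_{i(l)}\cap G)^{-1}$ is a finite union of $Y_l$-laminar sets.
\end{itemize}
These choices do not depend on $\alpha$ or $j$.

Take a continuous $f_0\colon\bG\to[0,1]$ that vanishes on $\bigcup K_l$ and equals $1$ outside $\bigcup O_l$. Then
\[
\Big\lVert c-\sum_lP_{Y_l}c\Big\rVert^2\le\ip{f_0c}{c}=\varphi_\alpha(xf_0x^*)\le\varphi_\alpha(u_sf_0u_s^*),
\]
and the right hand side converges to a limit that is at most $\eps^2$. Let $c_i$ be the sum of the vectors $P_{Y_l}c$ with $i(l)=i$. The $c_i$ have disjoint supports, so $\norm{\sum_i(f-t_i)c_i}\le\eps$ and $\sum_i\norm{c_i}\le\sqrt m$. In $\Delta_{\alpha,j}$ we replace first $c$ by $\sum_ic_i$, then $fc_i$ by $t_ic_i$, and then $t_i-f$ by $\chi_i$. This gives
\begin{equation}\label{eq:reduction}
\Big\lvert\Delta_{\alpha,j}-\sum_l\ip{V(\chi_{i(l)}v_j)}{P_{Y_l}c}\Big\rvert\le2\varphi_\alpha(u_sf_0u_s^*)^{1/2}+\eps+2\eps\sqrt m.
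\end{equation}
The limit of the right hand side is at most $7\sqrt\eps$. As $\eps$ is arbitrary, the proposition reduces to the following claim.

\begin{claim}\label{claim:far}
For each $l$, we have $\lim_\alpha\lim_{j\to\omega}\abs{\ip{V(\chi_{i(l)}v_j)}{P_{Y_l}c}}=0$.
\end{claim}

Write $Y=Y_l$, $\chi=\chi_{i(l)}$ and $D=(C_{i(l)}\cap G)^{-1}$, and fix $0<\eta\le1$. Let $c'$ be the vector given by Lemma~\ref{lem:innovation}. Since $D$ is a finite union of $Y$-laminar sets, the map $y\mapsto(P_Dy)c'$ on $M_0$ extends to an operator $R=R_{\alpha,j}$ on $L^2(M)$. Its norm is at most a constant $\kappa$ that is independent of $\alpha$ and $j$.

Put $\check\chi(g)=\chi(g^{-1})$ and $y_j=(\chi v_j)^*=\check\chi v_j^*$. The sequence $(y_j)$ is null, has $\norm{y_j}_2\le2$, and is supported in $U=\{g:\check\chi(g)\ne0\}\subset D$. Approximating by finite sums, we see that $\ip{V(\chi v_j)}{c'}=\ip{\zeta}{Ry_j}$. Hence
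\begin{equation}\label{eq:split}
\abs{\ip{V(\chi v_j)}{P_Yc}}\le2\eta+2\kappa\,\varphi_\alpha(1-T_\alpha)^{1/2}+\norm{T_\alpha Ry_j}.
\end{equation}
To estimate the last term we show that, for fixed $\alpha$ and $T\in\cA$,
\begin{equation}\label{eq:commute}
\norm{TRy_j-RTy_j}\to0\qquad\text{and}\qquad\norm{Ty_j-\check\chi Tv_j^*}_2\to0
\end{equation}
as $j\to\infty$. We may assume that $T=f_1b_1u_h$, with $f_1\in C(\bG)$ real, $b_1\in B$ and $h\in G$.

The second limit holds because $\check\chi$ commutes with $f_1$ and $b_1$, because $\check\chi(hg)-\check\chi(g)\to0$ as $\abs g\to\infty$, and because $(v_j^*)$ is null.

For the first, note that $hU-D$ is finite, since $f(g^{-1}h^{-1})-f(g^{-1})\to0$ as $\abs g\to\infty$. As $(y_j)$ is null, it follows that $b_1u_hRy_j-Rb_1u_hy_j\to0$. It remains to see that $f_1R-Rf_1$ tends to $0$ along null sequences. By (B2) and \eqref{eq:id}, we have $(g,gk)\ge\abs g-t_0$ for some constant $t_0$ and all $g\in D$, $k\in Y$. Given $\beta>0$, fact (B1) therefore gives a finite set $\Omega$ such that
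\[
\abs{f_1(gk)-f_1(g)}<\beta\qquad(g\in D-\Omega,\ k\in Y).
\]
Let $R'=RP_{G-\Omega}$, and let $P_k$ be the projection associated with the set $\{g:k\beta\le f_1(g)<(k+1)\beta\}$, for $k\in\mathbb Z$. Since $c'$ is supported in $Y$, we have $P_{k'}R'P_k=0$ whenever $\abs{k-k'}\ge2$. So the commutator of $\sum_kk\beta P_k$ with $R'$ is
\[
\beta\sum_kP_{k+1}R'P_k-\beta\sum_kP_{k-1}R'P_k,
\]
which has norm at most $2\beta\kappa$. Thus $\norm{f_1R'-R'f_1}\le4\beta\kappa$. As $R-R'$ tends to $0$ along null sequences and $\beta$ is arbitrary, this proves \eqref{eq:commute}.

By \eqref{eq:commute}, $\lim_{j\to\omega}\norm{T_\alpha Ry_j}\le2\kappa\,\Phi^-(T_\alpha)^{1/2}$. Together with \eqref{eq:orth} and \eqref{eq:split}, this bounds the upper limit in Claim~\ref{claim:far} by $2\eta$. Letting $\eta\to0$ proves the claim, and with it the proposition.
\end{proof}

We can now pass from a subalgebra to its normaliser.

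\begin{proposition}\label{prop:normaliser}
Let $A\subset qMq$ be amenable, with $A\not\prec B\rtimes\Stab(\xi)$ for every $\xi\in\bG$. If $\cG$ is a normalising group for $A$, then there is a nonzero $\cG$-invariant subtracial functional on $\cA$.
\end{proposition}

\begin{proof}
Points of $G$ have trivial stabiliser, so $A\not\prec B$. Fix a null sequence $v_j\in\cU(A)$, with functionals $\Phi^\pm$. Let $\varphi\in\cS_q$ be $\cU(A)$-invariant, as in Lemma~\ref{lem:exists}. Since $\cG$ normalises $A$, the functional $u\cdot\varphi$ is $\cU(A)$-invariant for each $u\in\cG$.

We use the standard form of $\cA^{**}$ \cite{Haagerup}, with conjugation $J$. Each positive functional $\phi$ on $\cA$ is represented by a unique vector $\phi^{1/2}$ in the positive cone. Vectors in the cone have non-negative inner products, and
\begin{equation}\label{eq:PS}
\norm{\phi_1^{1/2}-\phi_2^{1/2}}^2\le\norm{\phi_1-\phi_2}.
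\end{equation}
The operators $\sigma(u)=\iota(u)J\iota(u)J$ form a unitary representation of $\cG$ on the range of $\sigma(q)$, and $\sigma(u)\varphi^{1/2}=(u\cdot\varphi)^{1/2}$.

Let $\nu$ be the vector of least norm in the closed convex hull of $\sigma(\cG)\varphi^{1/2}$. It is $\cG$-invariant, and it is a bounded vector because bounded vectors form a closed convex set. If $\nu\ne0$, the functional it represents is the one we want.

Suppose that $\nu=0$. For a finite set $\Omega\subset\cG$, the expression
\[
\sum_{w\in\Omega}\ip{\sigma(w)\,\cdot\,}{(\Phi^-)^{1/2}}
\]
is a continuous linear functional that is non-negative on $\sigma(\cG)\varphi^{1/2}$. Since $\nu=0$, its infimum on this orbit is $0$. Hence there is a net $u_\alpha\in\cG$ such that $\ip{\sigma(wu_\alpha)\varphi^{1/2}}{(\Phi^-)^{1/2}}\to0$ for every $w\in\cG$. By \eqref{eq:PS},
\[
\norm{(wu_\alpha)\cdot\varphi-\Phi^-}\to2\tau(q)\qquad(w\in\cG).
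\]
Passing to a subnet, we may assume that $u_\alpha\cdot\varphi$ has a weak$^*$ limit $\psi$. Then $(wu_\alpha)\cdot\varphi\to w\cdot\psi$. Each $w\cdot\psi$ is $\cU(A)$-invariant, so its measure is carried by $Z_0$ by Lemma~\ref{lem:atoms}. Proposition~\ref{prop:NS} now gives $w\cdot\psi=\Phi^+$ for every $w\in\cG$. In particular, $\psi$ is $\cG$-invariant.
\end{proof}


\section{Main results}\label{sec:main}

All the results of the introduction follow from the next statement.

\begin{proposition}\label{prop:main}
Let $A\subset qMq$ be amenable, and let $\cG$ be a normalising group for $A$. If $\cG''$ has no nonzero amenable direct summand, then $A\prec B$ or $\cG''\prec B\rtimes H_i$ for some $i$.
\end{proposition}

\begin{proof}
There is $\xi\in\bG$ with $A\prec B\rtimes\Stab(\xi)$. Otherwise Proposition~\ref{prop:normaliser} and Lemmas~\ref{lem:atoms} and~\ref{lem:amenable} would produce an amenable summand of $\cG''$.

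Suppose that $A\not\prec B$. Then $\cU(A)$ contains a null sequence, so $\Stab(\xi)$ is infinite. By Lemma~\ref{lem:stabilisers}, $A\prec B\rtimes K$ for an almost malnormal subgroup $K$ that is either some $H_i$ or virtually cyclic. Lemma~\ref{lem:malnormal} gives $\cG''\prec B\rtimes K$. If $K$ were virtually cyclic then $B\rtimes K$ would be amenable, and Theorem~\ref{thm:popa}(2) would give an amenable summand of $\cG''$. So $K=H_i$ for some $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that $N$ is not amenable. Then there is a nonzero central projection $q\in N$ such that $Nq$ has no amenable summand. The unitaries $uq$, for $u$ in the normaliser of $A$, form a normalising group for $Aq$ that generates $Nq$. By Proposition~\ref{prop:main}, either $Aq\prec B$ or $Nq\prec B\rtimes H_i$ for some $i$. These imply (1) and (2) respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
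Strong solidity passes to subalgebras, which gives one direction. Conversely, suppose that every $L(H_i)$ is strongly solid, and that $A\subset L(G)$ is diffuse and amenable with $N$ non-amenable. Take $q$ as in the last proof. As $Aq$ is diffuse, we have $Nq\prec L(H_i)$ for some $i$. So there is a normal unital homomorphism $\theta$ from $Nq$ to a corner of $M_k(L(H_i))$. Its image has no amenable summand, and is generated by unitaries that normalise the diffuse amenable algebra $\theta(Aq)$.

The algebra $L(H_i)$ is diffuse, so its direct summands are strongly solid. In particular, the summand on which its centre is diffuse is amenable, and the rest is a direct sum of strongly solid $\mathrm{II}_1$ factors. Cutting $\theta$ by a central projection, we find that some finite amplification of one of these factors is not strongly solid. This is impossible, since strong solidity of $\mathrm{II}_1$ factors is preserved by finite amplifications \cite[Proposition~5.2]{Houdayer}.
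\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Fix an infinite hyperbolic group with property (T). By \cite[Theorem~1.1]{AMO}, every finitely generated group $H$ embeds as a proper subgroup in a quotient $G_H$ of this group, so that $G_H$ is hyperbolic relative to $H$. Take $H$ to be nontrivial, torsion-free and soluble. Then $H$ is malnormal in $G_H$. An element with finite conjugacy class centralises a finite index subgroup of each conjugate of $H$, so it lies in every such conjugate and is trivial. Thus $L(G_H)$ is a $\mathrm{II}_1$ factor with property (T), and it is strongly solid by Corollary~\ref{corB}.

There are continuum many isomorphism classes of such $H$. For instance, following Hall \cite{Hall}, take the upper triangular $3\times3$ matrices over $\mathbb Z[t^{\pm1}]$ with diagonal $(1,t^k,1)$, and factor out the central subgroup spanned by an arbitrary set of monomials. A countable group has only countably many finitely generated subgroups, so there are continuum many isomorphism classes of groups $G_H$. Finally, $G\mapsto L(G)$ is countable-to-one on groups with property (T) and infinite nontrivial conjugacy classes \cite[\S4]{PopaICM}.
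\end{proof}

We end with some problems that our argument leaves open. The theorem of Popa and Vaes allows an arbitrary base algebra $B$, and ours does not. Proposition~\ref{prop:normaliser} holds for any $B$, so the missing step is a relative form of Lemma~\ref{lem:amenable}.

\begin{question}
Does Theorem~\ref{thmA} hold for non-amenable $B$, with amenability replaced by amenability relative to $B$?
\end{question}

We used the properness of the action on $X$ to obtain a compact boundary, and again in Section~\ref{sec:swingers}. However, swingers exist for infinite bounded sets in the acylindrical setting \cite{MM}.

\begin{question}
Is there a version of Theorem~\ref{thmA} for acylindrical actions on hyperbolic spaces, in which the second alternative says that a corner of $N$ is concentrated on a bounded set?
\end{question}

Lastly, Proposition~\ref{prop:NS} suggests that a diffuse subalgebra can fix only very few functionals at infinity. We do not know whether two amenable algebras containing it must fix a common one. This would give the Peterson--Thom property for hyperbolic groups.

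\begin{question}
Let $G$ be hyperbolic. Do two amenable subalgebras of $L(G)$ with diffuse intersection generate an amenable algebra?
\end{question}

\end{document}
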